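\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\bD}{\overline D}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On convex bodies with congruent planar projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ and $L$ be convex bodies in $\E^d$, $d\ge3$. We prove that if their projections onto all two-dimensional subspaces are directly congruent, then $K$ is a translate of $L$ or of $-L$. No regularity or lack of symmetry is assumed. When reflections are allowed there are exceptions, discovered by Zhang, and we determine all of them. Every exception for $k$-dimensional projections with $k\le d-2$ is on the same list. For every $k$, we extend the uniqueness theorem of Myroshnychenko and Ryabogin from polytopes to a class that contains most convex bodies.
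\end{abstract}

\maketitle

\section{Introduction}

We study a question that goes back to Nakajima and S\"uss; see \cite[Problem 3.2]{Ga}.

\begin{problem}\label{pr}
Let $2\le k\le d-1$, and let $K,L\subset\E^d$ be convex bodies whose projections $K|H$ and $L|H$ are congruent for every $k$-dimensional subspace $H$. Must $K$ be a translate of $\pm L$?
\end{problem}

Two sets in $H$ are \emph{congruent} if an orthogonal map of $H$ takes one to a translate of the other. They are \emph{directly congruent} if this map can be chosen to have determinant $1$.

Myroshnychenko and Ryabogin \cite{MR} answered Problem \ref{pr} affirmatively for polytopes. Zhang \cite{Z} then showed that the general answer is negative. His construction works with direct congruences when $k\ge3$, but for $k=2$ it needs reflections. For directly congruent planar projections, an affirmative answer was given by Golubyatnikov \cite{Go} when the projections have no rotational symmetries (see also \cite{M}), and by Ryabogin \cite{R} when no translations are allowed (see also \cite{Ma}). Results under conditions on the diameters are in \cite{ACR}. Rotationally symmetric projections do occur: by \cite{MRS}, all planar projections of a non-spherical body can have a symmetry of order three. We remove all the extra hypotheses.

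\begin{theorem}\label{th1}
Let $K$ and $L$ be convex bodies in $\E^d$, $d\ge3$, whose projections onto every two-dimensional subspace are directly congruent. Then $K$ is a translate of $L$ or of $-L$.
\end{theorem}

Next we allow reflections. Let $q$ be a quadratic form with eigenvalues $a_1>a_2\ge\dots\ge a_{d-1}>a_d$, and let $u_1,\dots,u_d$ be the coordinates in a corresponding orthonormal eigenbasis $e_1,\dots,e_d$. Let $\psi,\chi$ be continuous functions on $[a_d,a_1]$, neither identically zero, with $\psi=0$ on $[a_d,a_2]$ and $\chi=0$ on $[a_{d-1},a_1]$. On the unit sphere put
\begin{equation}\label{PN}
P(u)=\sgn(u_1)\,\psi(q(u)),\qquad N(u)=\sgn(u_d)\,\chi(q(u)).
\end{equation}
We call $(K,L)$ a \emph{Zhang pair} if, after translating the two bodies, their support functions are
$$
h_K=w+P+N,\qquad h_L=w+P-N
$$
for some such $P,N$ and some even function $w$. The examples in \cite{Z} are of this kind, with $w$ a function of $q$.

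\begin{theorem}\label{th2}
Let $K$ and $L$ be convex bodies in $\E^d$, $d\ge3$, such that $K$ is not a translate of $\pm L$.

{\rm(i)} Their projections onto all two-dimensional subspaces are congruent if and only if $(K,L)$ is a Zhang pair and $w$ is a function of $q$ on every great circle on which neither $P$ nor $N$ vanishes identically.

{\rm(ii)} If $3\le k\le d-2$ and their projections onto all $k$-dimensional subspaces are congruent, then $(K,L)$ is one of the pairs described in {\rm(i)}.
\end{theorem}

\begin{corollary}\label{cor}
If $k=2$ or $k\le d-2$, and $h_K$ is real-analytic on the sphere, then Problem \ref{pr} has an affirmative answer for every $L$.
\end{corollary}

Since $w$ is not constrained everywhere, the bodies in (i) need not even be congruent. For $k=2$ this answers a question in \cite{Z} negatively; see Section \ref{last}.

Our last theorem is much easier. It covers every $k$ and contains \cite[Theorem 1]{MR}.

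\begin{theorem}\label{th3}
Let $2\le k\le d-1$. Suppose that, for a dense set of $k$-dimensional subspaces $H$, the only orthogonal symmetries of $(K-K)|H$ are $\pm I$. Then Problem \ref{pr} has an affirmative answer for every $L$. The hypothesis holds if $K$ has at most countably many extreme points, and it holds for a residual set of convex bodies.
\end{theorem}

We do not classify the exceptions when $k=d-1\ge3$, and for $3\le k\le d-2$ we do not find the exact condition on $w$. The companion problem for sections is not treated here.

The equality of widths, our starting point, is a standard step (cf.\ \cite{Go,R,M}). Selecting one congruence on an open set of subspaces is an idea from \cite{MR}. Fourier coefficients along great circles are used in \cite{MRS}, and the operators that we apply to them are those of Guillemin and Kazhdan \cite{GK}.

Section 2 contains the tools, Sections 3 and 4 prove Theorems \ref{th1} and \ref{th2}, and Section 5 contains the remaining proofs and the examples.

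\subsection{Notation}
We write $\G(d,k)$ for the Grassmannian. A two-dimensional subspace $H$ is identified with the great circle $H\cap S^{d-1}$ and is called a \emph{circle}. We write $R\equiv R'$ on $H$ if $R-R'$ is linear there. For a quadratic form $q(x)=x\cdot Qx$, the eigenvalues of its restriction to a circle $H$ are $\lambda(H)\ge\mu(H)$, and $\Lambda=\lambda-\mu$. If $\Lambda>0$, the corresponding unit eigenvectors $\eta,\eta'$ are the \emph{major} and \emph{minor axes}, and $\sigma_H$ is the reflection of $H$ that fixes $\eta$. The forms $\alpha q+\beta|x|^2$, $\alpha\ne0$, are called \emph{equivalent} to $q$.

\section{Definitions and Auxiliary Results}

We use two known theorems.

\begin{theorem}[{\cite[Theorem 1.3]{M}}]\label{hedge}
Let $2\le k\le d-1$, and let $h,\tilde h$ be continuous on $S^{d-1}$. If on each $k$-dimensional subspace $\tilde h(u)\equiv h(u)$ or $\tilde h(u)\equiv h(-u)$, then one of these relations holds on the whole sphere.
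\end{theorem}

\begin{theorem}[see \cite{GR}]\label{radon}
Let $1\le j<k$ and $j+k\le d$. A continuous function on $\G(d,j)$ is determined by its averages over the sets $\{E:E\subset H\}$, $H\in\G(d,k)$.
\end{theorem}

\begin{lemma}\label{down}
Let $1\le j<k$ and $j+k\le d$. If the $k$-dimensional projections of $K$ and $L$ are congruent, then so are the $j$-dimensional ones.
\end{lemma}

\begin{proof}
Fix $E_0\in\G(d,j)$. Let $\Phi(C)$ be the least Hausdorff distance from $C$ to an isometric copy of $K|E_0$. The average of $\Phi(K|E)$ over $E\subset H$ depends only on the congruence class of $K|H$. By Theorem \ref{radon}, $\Phi(L|E_0)=\Phi(K|E_0)=0$.
\end{proof}

Let $K,L$ be as in Problem \ref{pr}. The case $j=1$ shows that $h_K$ and $h_L$ have the same even part $w$. Denote their odd parts by $f$ and $g$, and from now on put
$$
P=\tfrac12(f+g),\qquad N=\tfrac12(f-g).
$$
These functions are Lipschitz. By translating $K$ and $L$ we can add arbitrary linear functions to $P$ and $N$. Consider the open set
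$$
\Omega=\{H\in\G(d,2):\ \text{neither $P$ nor $N$ is linear on $H$}\}.
$$
By Theorem \ref{hedge}, $K$ is a translate of $\pm L$ if and only if $\Omega=\emptyset$.

\begin{lemma}\label{interp}
Suppose that each $E$ near $E_0\in\G(d,2)$ carries a form $p_E$ of degree $n$, and that $p_E=p_{E'}$ on $E\cap E'$. Then there is a form $p$ on $\E^d$ whose restriction to each $E$ sufficiently near $E_0$ is $p_E$.
\end{lemma}

\begin{proof}
The $p_E$ define a function $p$ on an open cone. Choose a basis $u_0,v_1,\dots,v_{d-1}$ with $u_0\in E_0$ and with every $\operatorname{span}(u_0,v_i)$ near $E_0$. For small $s$, the function $p(u_0+\sum s_iv_i)$ is a polynomial of degree at most $n$ in each $s_i$, so it is a polynomial. Its degree is at most $n$ along an open set of lines, so its total degree is at most $n$. It remains to homogenize.
\end{proof}

For the rest of this section $d=3$. We represent a circle by a unit normal $\xi$, and we shrink open sets $U$ of circles to small caps whenever convenient. On the manifold of positive orthonormal frames $(u,v,\xi)$ define vector fields
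$$
V:\ \dot u=v,\ \dot v=-u;\qquad X:\ \dot v=\xi,\ \dot\xi=-v;\qquad Y:\ \dot u=\xi,\ \dot\xi=-u,
$$
the remaining vector being fixed in each case. Then $[V,X]=-Y$, $[V,Y]=X$ and $[X,Y]=-V$. A function $c$ has \emph{weight} $m$ if $Vc=imc$. The operators $D=X+iY$ and $\bD=X-iY$ raise and lower the weight by one, and
\begin{equation}\label{comm}
[D,\bD]c=-2mc\quad\text{if $c$ has weight $m$.}
\end{equation}
Functions of weight $0$ are functions of $\xi$, and on them $D\bD=\bD D=\Delta$ is the spherical Laplacian. In a conformal coordinate, $D$ is a Cauchy--Riemann operator up to terms of order zero.

The Fourier coefficient
$$
c_m=c_m(f)=\frac1{2\pi}\int_0^{2\pi}f(u\cos\theta+v\sin\theta)e^{-im\theta}\,d\theta
$$
is a Lipschitz function of weight $m$. The function $f(u)=\sum c_m$ is annihilated by $2X=D+\bD$. Hence
\begin{equation}\label{transport}
Dc_m+\bD c_{m+2}=0 ,
\end{equation}
and the same holds for any Lipschitz function in place of $f$. We put $b_m=mc_m$. By the Riemann--Lebesgue lemma, $b_m\to0$ as $m\to\infty$. Unless stated otherwise, $m$ is odd.

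We will differentiate Lipschitz functions twice. If $a$ is locally bounded and $Z$ is a Lipschitz vector field, then $Za$ is a distribution in $W^{-1,\infty}_{\rm loc}$, and it can be multiplied by Lipschitz functions. Mollification shows that the Leibniz rule $Z(ab)=(Za)b+aZb$ and the commutation formulas remain valid for Lipschitz $b$. All our identities are meant in this sense.

\begin{lemma}\label{branch}
Suppose that on each circle of a non-empty open set $U\subset\Omega$ we have $g\equiv f\circ\varphi_H$ for some orthogonal $\varphi_H$. Then, over a smaller open set, one of the following holds for all $m\ge3$:
\begin{align}
c_m(g)&=e^{im\varphi}c_m(f),&&\text{$\varphi$ real, of weight $0$, $\sin\varphi\ne0$;}\tag{R}\\
c_m(g)&=\varepsilon^{2m}\,\overline{c_m(f)},&&\text{$\varepsilon$ of weight $1$, $|\varepsilon|=1$.}\tag{M}
\end{align}
Here $\varphi$ and $\varepsilon$ are Lipschitz. If all $\varphi_H$ are rotations, we obtain {\rm(R)}.
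\end{lemma}

\begin{proof}
On each circle, a rotation gives (R) and a reflection gives (M), the mirror being the line where $\varepsilon=1$. We have $\sin\varphi\neq0$ because $U\subset\Omega$. Since $f$ is not linear on these circles, we may assume that $c_n(f)\ne0$ over $U$ for some $n\ge3$. Then $e^{in\varphi}$, or $\varepsilon^{2n}$, is a known Lipschitz function. This leaves finitely many Lipschitz branches. Each is valid on a closed subset of $U$, and one of these subsets has an interior point.
\end{proof}

We say that $f$ is \emph{geometric} on $U$ if at each frame over $U$ there is a $\zeta$ with $|\zeta|<1$ and $b_{3+2j}=b_3\zeta^j$ for all $j\ge0$. Such sequences arise as follows. Suppose that $x_j\to0$ and
\begin{equation}\label{rec}
Ax_j+A_0x_{j+1}+\overline Ax_{j+2}=0\quad(j\ge0),\qquad A_0\in\mathbb R,\quad (A,A_0)\ne(0,0).
\end{equation}
Then $x_j=x_0\zeta^j$ with $|\zeta|<1$, and $\zeta$ can be taken real if $A$ is real. Indeed, if $A=0$ we take $\zeta=0$. Otherwise the product of the characteristic roots has modulus one, so at most one root lies in the open unit disc.

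\begin{lemma}\label{geom}
Suppose that {\rm(R)} or {\rm(M)} holds over $U\subset\Omega$ and that $f$ is geometric on $U$. Then, after shrinking $U$, we have $\zeta\ne0$, and there is a quadratic form $q$ on $\E^3$ such that on each circle of $U$ the function $q(u)$ is a positive multiple of $|1-\zeta(u,v,\xi)|^2$.
\end{lemma}

\begin{proof}
Since $b_3\ne0$, the function $\zeta=b_5/b_3$ is Lipschitz, of weight $2$.

Suppose first that $\zeta=0$ on an open set. There $Dc_3(f)=Dc_3(g)=0$ by \eqref{transport}. So $\nu=c_3(g)/c_3(f)$ is holomorphic and of modulus one, hence constant, and $\nu\ne\pm1$ because $U\subset\Omega$. For any real function, \eqref{comm} and \eqref{transport} give $\bD^3c_3=-(\Delta+2)\bD c_1$ and $\re\bD c_1=0$, so that $\re\bD^3c_3=0$. Applying this to $f$ and to $g$, we get $\bD^3c_3(f)=0$. But $Dc_3=0$ and \eqref{comm} imply $D^3\bD^3c_3=-720c_3$, a contradiction.

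We may therefore assume that $\zeta=s^2\ne0$ with $s$ of weight $1$. Write $b_m=Cs^m$ for $m\ge3$, with $C$ of weight $0$. Then \eqref{transport} becomes
$$
\frac{DC}m+\frac{s^2\bD C}{m+2}+\frac Cs\,(Ds+s^2\bD s)=0\qquad(m\ge3).
$$
Thus $C$ is a non-zero constant and $Ds+s^2\bD s=0$. This is an elliptic Beltrami equation with Lipschitz coefficients, so $s\in C^1$. By \eqref{transport} with $m=1$, the function $p=c_1-Cs$ satisfies $Dp=0$ and is smooth. Summing the Fourier series, we obtain
$$
f(u)=2\re\,(C\operatorname{artanh}s+p).
$$
The spherical gradient of $f$ at $u$ is
\begin{equation}\label{grad}
\nabla f=2\re\Big(\frac{iCs}{1-s^2}+ip\Big)\,v+2\re\Big(\frac{C\,Ys}{1-s^2}+Yp\Big)\,\xi .
\end{equation}
Here $Ys$ and $Yp$ are sums of terms of weights $0$ and $2$. Along a fixed circle $H$ we have $s=s_0e^{i\theta}$, and $q_H=|1-s^2|^2$ is a positive definite quadratic form in $u$. By \eqref{grad}, $q_H\nabla f$ has only the frequencies $0,\pm2,\pm4$. Hence the restriction to $H$ of $G(x)=|x|^2\nabla f(x/|x|)$ is a vector-valued quartic form divided by $q_H$. Neither complex linear factor of $q_H$ cancels, because the coefficient of $v$ in \eqref{grad} has a pole at each complex zero $\theta$ of $q_H$.

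We claim that $G$ is rational near a point $u_0$ of a circle of $U$; the argument is classical (cf.\ \cite{BM}). Choose a basis $u_0,v_1,v_2$ with $\operatorname{span}(u_0,v_i)\in U$, and let $R(x,y)$ be a component of $G(u_0+xv_1+yv_2)$ for small $x,y$. For each $x$, the eight functions $1,y,\dots,y^4,R,yR,y^2R$ of $y$ are linearly dependent. For each $y$, they form a vector over the field $\mathbb R(x)$. Any eight of these vectors therefore have zero determinant, so all of them satisfy one non-trivial linear relation over $\mathbb R(x)$. This relation expresses $R$ as a rational function.

Write $G=\mathbf p/q$ near $u_0$, with real forms having no common factor. The components of $\mathbf p$ and $q$ have finitely many common zeros in $\mathbb{CP}^2$. On a circle of $U$ that passes near $u_0$ and whose complexification avoids these zeros, the fraction stays reduced, so $q$ is proportional to $q_H$. Thus $q$ is quadratic, and the lemma follows by continuity, after a change of sign if necessary.
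\end{proof}

\begin{lemma}\label{ratio}
Let $q,\tilde q$ be quadratic forms on $\E^3$. Suppose that on each circle of an open set they are positive definite and have the same ratio $\lambda/\mu\ne1$. Then $q$ and $\tilde q$ are proportional.
\end{lemma}

\begin{proof}
The trace and the determinant of $q$ on $\xi^\perp$ are the quadratic forms $T(\xi)=(\operatorname{tr}Q)|\xi|^2-q(\xi)$ and $S(\xi)=\xi\cdot(\operatorname{adj}Q)\xi$. By hypothesis, $T^2\tilde S=\tilde T^2S$ as polynomials.

Suppose that one of the forms, say $q$, is non-degenerate. Then $S$ is irreducible. It does not divide $T$, since otherwise the eigenvalues of $Q$ would have equal sums $a_i^{-1}+a_j^{-1}$, $i\neq j$, and $Q$ would be scalar. So $\tilde S$ is a non-zero multiple of $S$, and $\tilde q$ is a multiple of $q$.

If both forms are degenerate, they are positive semidefinite of rank two. Then $T$ and $\tilde T$ are positive definite, hence irreducible over $\mathbb R$, while $S$ and $\tilde S$ are squares of linear forms. So $\tilde T$ is a multiple of $T$, and again $\tilde q$ is a multiple of $q$.
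\end{proof}

\section{Proof of Theorem \ref{th1}}

If $\Omega\ne\emptyset$, we project both bodies onto a three-dimensional subspace containing a circle of $\Omega$. So we may assume that $d=3$. By Lemma \ref{branch}, it suffices to show that \emph{{\rm(R)} cannot hold over a non-empty open set $U\subset\Omega$}.

\subsection{Main idea}
Both $f$ and $g$ satisfy \eqref{transport}. Under (R) this system is overdetermined, and its compatibility condition is a three-term recurrence for the $b_m$ ({\it Step 1}). The recurrence is non-trivial, so $f$ and $g$ are geometric ({\it Step 2}). Comparing the two resulting quadratic forms gives a contradiction ({\it Step 3}).

\subsection{Proof}
{\it Step 1}. Put
$$
\tau=\cot\varphi,\qquad \alpha=\tfrac12(\tau-i)D\varphi=-\frac{D\tau}{2(\tau+i)} .
$$
We substitute (R) in \eqref{transport} for $g$ and use \eqref{transport} for $f$. With $c_m=c_m(f)$, this gives
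$$
(1-e^{2i\varphi})Dc_m+i(D\varphi)b_m+ie^{2i\varphi}(\bD\varphi)b_{m+2}=0\qquad(m\ge3).
$$
Hence, for $y_m=\alpha b_m+\overline\alpha b_{m+2}$,
$$
Db_m=my_m,\qquad \bD b_{m+2}=-(m+2)y_m\qquad(m\ge3).
$$
For $m\ge5$, formula \eqref{comm} applied to $b_m$ reads $Dy_{m-2}+\bD y_m=2b_m$. Expanding by means of the last display, we get
\begin{equation}\label{three}
Ab_{m-2}+A_0b_m+\overline Ab_{m+2}=0\qquad(m\ge5),
\end{equation}
where
\begin{align*}
A&=D\alpha-2\alpha^2=-\frac{D^2\tau}{2(\tau+i)},\\
A_0&=D\overline\alpha+\bD\alpha-4|\alpha|^2-2=-\frac{\tau\Delta\tau}{1+\tau^2}-\frac{2|\nabla\tau|^2}{(1+\tau^2)^2}-2 .
\end{align*}

{\it Step 2}. The distributions $A$ and $A_0$ cannot both vanish on an open set. Indeed, $D^2\tau=0$ says that $\tau$ is smooth and that its Hessian is a multiple of the metric. So locally $\tau=c+e\cdot\xi$ for some $c\in\mathbb R$ and $e\in\E^3$. Then $\Delta\tau=-2(\tau-c)$ and $|\nabla\tau|^2=|e|^2-(\tau-c)^2$, whence
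$$
\tfrac12(1+\tau^2)^2A_0=-c\tau^3-3c\tau+c^2-|e|^2-1 .
$$
If $e=0$, then $A_0=-2$. If $e\ne0$, then $\tau$ runs over an interval, and $A_0=0$ would force $c=0$ and $|e|^2=-1$.

By \eqref{three} and its conjugate, $(A,A_0,\overline A)$ annihilates the vectors
$$
(b_{m-2},b_m,b_{m+2}),\qquad(\overline{b_{m+2}},\overline{b_m},\overline{b_{m-2}})\qquad(m\ge5).
$$
If they spanned $\mathbb C^3$ at some frame, three of them would form a matrix with a Lipschitz inverse nearby, and $A=A_0=0$ would hold on an open set. So at each frame their annihilator is non-zero. It is invariant under the antilinear involution $(z_1,z_2,z_3)\mapsto(\overline{z_3},\overline{z_2},\overline{z_1})$, and so it contains a non-zero fixed vector. Thus $x_j=b_{3+2j}$ satisfies a relation \eqref{rec}, and $f$ is geometric on $U$.

{\it Step 3}. By (R), $g$ is also geometric, with ratio $\tilde\zeta=e^{2i\varphi}\zeta$. Lemma \ref{geom}, applied to $f$ and to $g$, gives forms $q$ and $\tilde q$. On each circle of an open set, both have the eigenvalue ratio $(1+|\zeta|)^2/(1-|\zeta|)^2\ne1$. By Lemma \ref{ratio} they are proportional. Hence $\tilde\zeta=\zeta\neq0$ and $\sin\varphi=0$, a contradiction. \qed

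\section{Proof of Theorem \ref{th2}}

Part (ii) follows from (i) and Lemma \ref{down}.

The condition in (i) is sufficient. If $N$ or $P$ vanishes on a circle $H$, then $L|H$ is a translate of $\pm K|H$. Otherwise $\sigma_H$ preserves $w$ and $P$ and changes the sign of $N$.

To prove necessity, we assume that all planar projections are congruent and that $\Omega\ne\emptyset$. We begin with $d=3$.

\subsection{Main idea}
Call a circle $H\in\Omega$ \emph{$q$-good} if on all circles near $H$ we have $\lambda>\mu$ and
$$
P\circ\sigma\equiv P,\qquad N\circ\sigma\equiv-N,
$$
where $\sigma$ is the reflection in the major axis of $q$. Call it \emph{good} if it is $q$-good for some $q$. Replacing $L$ by $-L$ interchanges $P$ and $N$, so everything is symmetric under $(P,N,q)\mapsto(N,P,-q)$.

In {\it Step 1} we show that good circles are dense in $\Omega$. In {\it Step 2} we find $P$ and $N$ near a good circle: up to linear functions they are functions of $q$, with one exception. In {\it Step 3} we show that the boundary of the region where $P$ or $N$ is linear determines $q$. This allows us to extend the local picture to the whole sphere in {\it Step 4}. The exception is ruled out in {\it Step 5}, and {\it Step 6} deals with $w$.

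\subsection{Proof in the case $d=3$}
{\it Step 1}. By Lemma \ref{branch} and Section 3, every non-empty open subset of $\Omega$ contains a cap $U$ over which (M) holds. We show that $U$ contains a good circle.

For now, let $\eta$ denote the vector $u$ at which $\varepsilon=1$. Define $E_1,E_2,\kappa_1,\kappa_2$ by
$$
E_1-iE_2=\overline\varepsilon D\ \text{ on functions of $\xi$},\qquad \kappa_1+i\kappa_2=\overline\varepsilon^{\,2}D\varepsilon .
$$
The vector field $E_1$ on $U$ rotates the circle about $\eta$, and $E_2$ rotates it about the perpendicular axis. Rotation about the point at angle $\theta$ from $\eta$ is $\cos\theta\,E_1+\sin\theta\,E_2$. Since $\bD\varepsilon=-\kappa_1+i\kappa_2$, we have
\begin{equation}\label{EE}
[E_1,E_2]=\kappa_2E_1+\kappa_1E_2 .
\end{equation}
For coefficients of the form $t_m\varepsilon^m$ with $t_m$ real, put $r_m=mt_m$. The real and imaginary parts of \eqref{transport} are then
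\begin{equation}\label{tm}
E_1(t_m+t_{m+2})=-\kappa_1(r_m-r_{m+2}),\qquad E_2(t_m-t_{m+2})=\kappa_2(r_m+r_{m+2}).
\end{equation}

Now let $t_m=\varepsilon^{-m}c_m(f)$, $m\ge3$. By (M), $c_m(P)=\varepsilon^m\re t_m$ and $c_m(N)=i\varepsilon^m\im t_m$. So \eqref{tm} holds for $\re t_m$ and $\im t_m$, and therefore for $t_m$. With $\delta_m^\pm=r_m\pm2r_{m+2}+r_{m+4}$, it gives
\begin{gather*}
E_1(t_m-t_{m+4})=-\kappa_1\delta_m^-,\qquad E_2(t_m-t_{m+4})=\kappa_2\delta_m^+,\\
\kappa_2E_1\delta_m^++\kappa_1E_2\delta_m^-=-2\kappa_1\kappa_2(\delta_m^+-\delta_m^-).
\end{gather*}
Applying \eqref{EE} to $t_m-t_{m+4}$, we obtain
$$
\gamma_+\delta_m^++\gamma_-\delta_m^-=0,\qquad \gamma_+=E_1\kappa_2-3\kappa_1\kappa_2,\quad\gamma_-=E_2\kappa_1+3\kappa_1\kappa_2 .
$$

Suppose that at no point of $U$ do the real and imaginary parts of the vectors $(\delta_m^+,\delta_m^-)$ span $\mathbb R^2$. Then at each point $x_j=r_{3+2j}$ satisfies a relation \eqref{rec} with real $A$. So $f$ is geometric and $\zeta/\varepsilon^2$ is real. Hence $\eta$ is an axis of the form $q$ of Lemma \ref{geom}, and $U$ contains a $q$-good or a $(-q)$-good circle.

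Otherwise $\gamma_+=\gamma_-=0$ on a smaller cap. Consider the system
\begin{equation}\label{lam}
E_1\Lambda=-2\kappa_1\Lambda,\qquad E_2\Lambda=2\kappa_2\Lambda,\qquad E_j(\lambda+\mu)=2\kappa_j\Lambda\quad(j=1,2)
\end{equation}
for functions $\lambda>\mu$, where $\Lambda=\lambda-\mu$. By \eqref{EE}, the compatibility condition for $\log\Lambda$ is $\gamma_++\gamma_-=0$, and that for $\lambda+\mu$ is $\gamma_+-\gamma_-=0$. So there is a Lipschitz solution. The system \eqref{lam} is \eqref{tm} for $m=0,2$, with $t_0=(\lambda+\mu)/2$, $t_2=\Lambda/4$ and $t_4=0$. It therefore says that $\lambda\cos^2\theta+\mu\sin^2\theta$ is annihilated by $X$. Thus these quadratic forms on the circles of the cap agree at their intersections. By Lemma \ref{interp} they are restrictions of a single form $q$, whose major axis is $\eta$. Again $U$ contains a good circle.

\medskip
{\it Step 2}. Fix a non-scalar form $q$ with eigenvalues $a_1\ge a_2\ge a_3$, so that $\mu\le a_2\le\lambda$. The function $\lambda$ is locally constant only if $a_1=a_2$, and $\mu$ only if $a_2=a_3$. In these cases $q$ is equivalent to $z^2$, where $z=u\cdot e$ for some \emph{pole} $e$. Near a non-equatorial circle that misses the poles, we then put $M=z\vartheta$ for $z\geq0$, where $\vartheta$ is a continuous branch of the longitude, and we extend $M$ to an odd function.

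Call an odd function $R$ \emph{exact} on $H$ if $R\circ\sigma_H=R$. In this case $R=\sgn(u\cdot\eta)\psi_H(q)$ on $H$. The \emph{profile} $\psi_H$ is defined on $[\mu,\lambda]$, and $\psi_H(\mu)=0$. For $N$ we use these notions, and the next lemma, with $-q$ in place of $q$. So an exact $N$ equals $\sgn(u\cdot\eta')\chi_H(q)$, with $\chi_H(\lambda)=0$.

\begin{lemma}\label{local}
Let $R$ be an odd Lipschitz function with $R\circ\sigma\equiv R$ on all circles of a small cap $U$ on which $\lambda>\mu$.

{\rm(a)} If $R$ is exact on a non-empty open subset of $U$, it is exact on $U$. In this case $\psi_H(t)$ is locally independent of $H$ as long as $\mu(H)<t<\lambda(H)$.

{\rm(b)} If $a_1>a_2$, then $R-\ell$ is exact on $U$ for some linear $\ell$, which is unique if also $a_2>a_3$.

{\rm(c)} If $a_1=a_2$ and the circles of $U$ miss the poles, then $R-\ell-cM$ is exact on $U$ for some linear $\ell$ and some constant $c$.
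\end{lemma}

\begin{proof}
On each circle $R=F+\beta\sin\theta$, where $F$ is even in the angle $\theta$ from $\eta$, and $\beta=R(\eta')$. Exactness means that $\beta=0$.

The fields $E_1,E_2$ attached to the axis $\eta$ are analytic, and \eqref{lam} holds because $Xq=0$. By \eqref{EE} and \eqref{lam}, the fields $\sqrt\Lambda E_2$ and $\sqrt\Lambda E_1$ commute. So they are coordinate fields $\partial_x$ and $\partial_y$, and $\lambda=\lambda(x)$, $\mu=\mu(y)$. We use $t=q(u)$ in place of $\theta\in(0,\pi/2)$ and put $B=\beta/\sqrt\Lambda$. At the angles $\pm\theta$ we have
$$
R=F(x,y,t)\pm B\sqrt{\lambda-t}.
$$
Rotation about $u$ is proportional to $\sqrt{t-\mu}\,\partial_y\pm\sqrt{\lambda-t}\,\partial_x$, and it changes neither $t$ nor $R(u)$. The two signs together give
\begin{equation}\label{Fxy}
F_x=-\sqrt{t-\mu}\,B_y,\qquad F_y=-\frac{(\lambda-t)B_x+\lambda'B/2}{\sqrt{t-\mu}} .
\end{equation}
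Equating the mixed derivatives and comparing the coefficients of $t$, we find
\begin{equation}\label{B}
B_{xx}+B_{yy}=0,\qquad 2\Lambda B_{xx}+3\lambda'B_x+\mu'B_y+\lambda''B=0 .
\end{equation}
Thus $B$ is analytic, and (a) follows from \eqref{Fxy}.

By \eqref{B}, the derivatives of $B,B_x,B_y,B_{xy}$ are linear combinations of these four functions. So the solutions form a space of dimension at most four. Modulo multiples of $B,B_x,B_y$ we have
$$
B_{xx}=B_{yy}=0,\qquad 2\Lambda B_{xxx}=-\mu'B_{xy},\qquad 2\Lambda B_{xxy}=-3\lambda'B_{xy}.
$$
Modulo the same terms, applying $\partial_x^2+\partial_y^2$ to the second equation in \eqref{B} gives $4\lambda'\mu'B_{xy}/\Lambda=0$. So the dimension is at most three if $a_1>a_2>a_3$.

Each linear $\ell$ gives the solution $\ell(\eta')/\sqrt\Lambda$. If $a_2>a_3$, then $\eta'$ sweeps out a set with interior points, since generically $\xi$ is determined by $\eta'$ as the direction of $Q\eta'-\mu\eta'$. Hence linear functions give three independent solutions. This proves (b) for $a_2>a_3$.

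If $a_1=a_2$, then $\eta'$ is the highest point of the circle, and $M-\vartheta(\eta')z$ is exact on that circle. So $M$ gives a fourth independent solution, which proves (c).

Finally, if $a_2=a_3$, then $\eta'$ is an eigenvector of $Q$ and does not depend on $x$. Thus $B=\beta(y)/\sqrt{\Lambda(x)}$, and harmonicity gives $\beta''=\mathrm{const}\cdot\beta$. The linear functions vanishing at the poles supply two independent solutions. This completes the proof of (b).
\end{proof}

We record a consequence of (a) and of $\psi_H(\mu)=0$. Consider a path of circles near which $P$ is exact, except possibly at the last one, and suppose that $\mu^*=\max\mu$ is less than $\min\lambda$ along the path. Then, for each endpoint $H$,
\begin{equation}\label{van}
\psi_H=0\ \text{ on }[\mu(H),\mu^*].
\end{equation}
To see this, follow the path from $H$ until $\mu$ first takes the given value. The symmetric statement holds for $N$. In particular, if $N$ is exact near $H$ and $\lambda(H)>a_2$, then $\chi_H$ vanishes near $\lambda(H)$, since $\lambda$ has no local minimum at $H$.

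Call a $q$-good circle \emph{regular} if $P$ and $N$ become exact near it after subtracting linear functions. By (b), this is automatic when the eigenvalues of $q$ are distinct.

\medskip
{\it Step 3}. We say that $t_*$ is an \emph{edge} of a function of one variable if the function vanishes on an interval with endpoint $t_*$ but in no neighbourhood of $t_*$. An exact function whose profile has an edge in $(\mu,\lambda)$ is not linear on the circle.

\begin{lemma}\label{pin}
Let $\Gamma$ be a regular open arc of the curve $\{q=t_*\}$. Suppose that near $\Gamma$ one of $P,N$ equals $\psi(q)$, where $t_*$ is an edge of $\psi$. Then every circle of $\Omega$ that crosses $\Gamma$ transversally is $q$-good or $(-q)$-good.
\end{lemma}

\begin{proof}
Let $R$ be the function in question. Let $H'$ be a $q'$-good circle crossing $\Gamma$, which misses the poles if $q'$ has a double eigenvalue. The vector field $W=u\times Q'u$ is tangent to the level curves of $q'$. By Lemma \ref{local}, near $H'$ the function $R$ is the sum of a linear function, possibly a multiple of $M$, and a function annihilated by $W$ almost everywhere. So $WR$ agrees almost everywhere near $H'$ with a polynomial. Since $R=0$ on one side of $\Gamma$, this polynomial vanishes on the sphere.

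Hence $\psi'(q)\,Wq=0$ almost everywhere near the crossing point. So the polynomial $Wq$ vanishes on a set of positive measure, and thus on the whole sphere. Therefore $q'$ is constant along the level curves of $q$. As an irreducible conic determines its equation, $q'$ is equivalent to $q$.

Such circles $H'$ are dense among the circles of $\Omega$ that cross $\Gamma$ transversally, and on all of the latter $\mu<t_*<\lambda$. By continuity, on each of them $P$ is symmetric about one axis of $q$ and $N$ about the other, up to linear functions. The two alternatives are closed conditions. They exclude each other in $\Omega$, because an odd function that is symmetric about two perpendicular axes is zero. So locally only one of them occurs.
\end{proof}

\begin{lemma}\label{spread}
Let $H_0$ be $q$-good, let $P$ and $N$ be exact near $H_0$, and let one of their profiles on $H_0$ have an edge $t_*\in(\mu,\lambda)$. Then every circle in the component of $\Omega\cap\{\mu<t_*<\lambda\}$ containing $H_0$ has the same three properties.
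\end{lemma}

\begin{proof}
The set $\mathcal C$ of circles with these properties is open. Near any circle of the component, circles are parametrized by their points of intersection $(p,p')\in I\times I'$ with two small arcs of $\{q=t_*\}$.

Suppose that $(p,p')\in\mathcal C$. Then Lemma \ref{pin} applies near $p$, so all circles of $\{p\}\times I'$ are $(\pm q)$-good. By connectedness they are $q$-good, and by Lemma \ref{local}(a) they belong to $\mathcal C$. The same argument applies to the other factor. So if $I\times I'$ meets $\mathcal C$, it lies in $\mathcal C$. Hence $\mathcal C$ is also closed in the component.
\end{proof}

{\it Step 4}. Suppose that there is a regular $q$-good circle $H_0$. Translate the bodies so that $P$ and $N$ are exact near it. We index by $0$ the quantities attached to $H_0$. By symmetry we may assume that $a_1>a_2$, and, moving $H_0$ slightly, that $\lambda_0>a_2$. Then $\chi_0$ vanishes near $\lambda_0$, so
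$$
t_2=\sup\{t:\chi_0(t)\ne0\}\in(\mu_0,\lambda_0)
$$
is an edge. Let $\mathcal C$ be the component given by Lemma \ref{spread} for $t_*=t_2$.

(A) \emph{Every circle with $\mu<t_2$ and $\lambda\ge\lambda_0$ belongs to $\mathcal C$.} These circles join the sets $\{q<t_2\}$ and $\{q\ge\lambda_0\}$, which are disjoint and path connected in the projective plane. So they form a path connected family. Follow a path in this family from $H_0$, and suppose that $H_1$ is its first circle outside $\mathcal C$. The edge $t_2$ persists on $H_1$, so $N$ is not linear there. Hence $P$ is linear on $H_1$, that is, $\psi_1(t)=C\sqrt{t-\mu_1}$.

Let $\mu^*\le a_2$ be the maximum of $\mu$ on the path up to $H_1$. Then $\psi_0=\psi_1$ on $(\mu^*,\lambda_0)$, and \eqref{van} holds at both ends. If $C=0$, then $\psi_0=0$, contrary to $H_0\in\Omega$. If $C\ne0$, then $\mu_1=\mu^*$ and $\psi_0(t)=C\sqrt{(t-\mu^*)_+}$. So on $H_0$ the function $P$ is linear if $\mu_0=\mu^*$, and is not Lipschitz if $\mu_0<\mu^*$. Both are impossible.

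(B) \emph{We have $t_2\le a_2$.} Otherwise, by (A), all circles through $e_1$ lie in $\mathcal C$. For $a_2<t<t_2$, the function $N$ is then locally constant, hence constant, on the oval $\{q=t,\ u_1>0\}$. But it takes opposite values at the two points where a circle through $e_1$ meets this oval. So $\chi_0=0$ on $(a_2,t_2)$, contrary to the choice of $t_2$.

In particular $a_3\le\mu_0<a_2$. The symmetric argument now shows that $t_1=\inf\{t:\psi_0(t)\ne0\}$ is an edge and that $t_1\ge a_2$.

(C) \emph{Formula \eqref{PN} holds on all circles of $\mathcal D=\{\mu<t_2,\ \lambda>t_1\}$.} This family is path connected and contains $H_0$. Along a path in $\mathcal D$ starting at $H_0$ both edges persist, so the path cannot leave $\Omega$. Thus $\mathcal D\subset\mathcal C$. On $\mathcal D$ we may choose $\eta\cdot e_1>0$ and $\eta'\cdot e_3>0$.

For each $t\in(a_3,a_1)$, the family $\mathcal D\cap\{\mu<t<\lambda\}$ is connected and contains the circle $e_2^\perp$. So all profiles on $\mathcal D$ are restrictions of the profiles $\psi,\chi$ on $e_2^\perp$. We have $\psi=0$ on $[\mu_0,t_1]$. We also have $\psi=0$ on $[a_3,\mu_0]$, because $\mu$ takes all these values on $\mathcal D$. Likewise $\chi=0$ on $[t_2,a_1]$. This proves (C).

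(D) \emph{Formula \eqref{PN} holds on the whole sphere.} Suppose that it fails at a point $p$, and hence near $p$. The circles of $\mathcal D$ cover $\{q>t_1\}\cup\{q<t_2\}$, so $t_2\le q(p)\le t_1$. By symmetry we may assume that $N(p)\ne0$, and we may choose $p$ so that the circle $H$ through $p$ and $e_1$ misses $e_2$. Since $N=0$ near $e_1$, the function $N$ is not linear on $H$.

We have $\mu(H)<a_2\le t_1<\lambda(H)$, so $H$ crosses $\{q=t_1\}$ transversally at some point. Joining this point to a generic point of $\{q<t_2\}$, we obtain a circle of $\mathcal D$. Hence $P=\pm\psi(q)$ near the crossing point. So $H\in\Omega$, and $H$ is $(\pm q)$-good by Lemma \ref{pin}. It is regular, since the eigenvalues of $q$ are distinct.

Now apply (A)--(C) to $H$ and $\pm q$ in place of $H_0$ and $q$. The resulting family again contains $e_2^\perp$. Hence the sign is $+$, the linear functions to be subtracted are zero by Lemma \ref{local}(b), and the profiles are $\psi$ and $\chi$. Thus $N(p)=\pm\chi(q(p))=0$, a contradiction.

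\medskip
{\it Step 5}. It remains to exclude the possibility that no good circle is regular. In that case the form of every good circle has a double eigenvalue. Choose a good circle $H_0$ that misses its poles. By symmetry and Lemma \ref{local}, we may assume that $q=z^2$ and that $P$ and $N-cM$ are exact near $H_0$, where $c\ne0$. The profile of $N-cM$ vanishes near $\lambda_0\in(0,1)$. So $N=cz\vartheta$ in a neighbourhood $O$ of the highest point $p$ of $H_0$.

Let $H'$ be a good circle that meets $O$ and misses its own poles, and let $Z$ be the field of rotations about those poles. By Lemma \ref{local}, $ZN$ is linear near $H'$. In $O$ we have
$$
ZN=c(Zz)\vartheta+czZ\vartheta .
$$
The function $Z\vartheta$ is rational and $\vartheta$ is not, so $Zz=0$. Thus $H'$ has the same poles as $H_0$. As in the proof of Lemma \ref{pin}, every circle of $\Omega$ that meets $O$ is therefore $(\pm q)$-good.

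Rotate $H_0$ about $p$ towards the meridian through $p$. This gives circles $H_s$, $0\le s<1$, with $\mu=0$ and with $\lambda$ increasing to $1$. The function $N$ is not linear on $H_s\cap O$. As long as the preceding circles are $q$-good, the profile of $P$ on $[0,\lambda_0]$ does not change, so $P$ is not linear on $H_s$ either. Hence all $H_s$ are $q$-good.

By Lemma \ref{local}(a), $N-cM$ is exact on each $H_s$, the branch of $\vartheta$ being continued along the path. By \eqref{van}, its profile vanishes on $[\lambda_0,\lambda(H_s)]$. So $N=cz\vartheta$ on the arc of $H_s$ where $z\ge\sqrt{\lambda_0}$. As $s\to1$, the longitude changes by $\pi/2$ along subarcs that shrink to the pole. This contradicts the continuity of $N$.

\medskip
{\it Step 6}. We have shown that $(K,L)$ is a Zhang pair, and so $\Omega=\mathcal D$. We claim that \emph{for $H\in\Omega$, the only reflection $\sigma$ with $P\circ\sigma\equiv P$ and $N\circ\sigma\equiv-N$ on $H$ is $\sigma_H$.}

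If there were another, a non-trivial rotation of $H$ would preserve $P$ and $N$ up to linear functions. Such rotations form a closed group that does not contain $-I$, so one of them has odd order at least three. The supports of the distributions $P+P''$ and $N+N''$ on $H$ are non-empty and centrally symmetric. They would thus be invariant under a rotation through an angle at most $\pi/3$. But they miss the sets $\{q<t_1\}$ and $\{q>t_2\}$, respectively, and one of these sets contains an open arc of length at least $\pi/2$. This proves the claim.

By Section 3, the circles on which $g\equiv f\circ\varphi_H$ for some rotation $\varphi_H$ form a closed nowhere dense subset of $\Omega$. On the other circles of $\Omega$ the congruence between the projections is a reflection, hence it is $\sigma_H$. By continuity, $w\circ\sigma_H=w$ for all $H\in\Omega$. Since $w$ is even, this means that it is a function of $q$ on $H$.

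\subsection{Proof in the case $d>3$}
Let $F$ be a three-dimensional subspace containing a circle $E\in\Omega$. By the case $d=3$, there are linear functions $\ell_F,\ell'_F$ such that $P-\ell_F$ and $N-\ell_F'$ have the form \eqref{PN} on $F$, with some $q_F,\psi_F,\chi_F$. By Step 6, the major axis of $q_F$ on $E$ does not depend on $F$. Neither does the restriction of $\ell_F$ to $E$, since it agrees with $P$ near the minor axis. The same applies to $\ell_F'$.

Fix $E_0\in\Omega$. Two intersecting circles lie in a common $F$, so Lemma \ref{interp} applies to these restrictions. After translating the bodies, we may therefore assume that $\ell_F=\ell_F'=0$ whenever $F$ contains a circle near $E_0$.

Fix $0<s_1<s_2<\max_{E_0}|P|$. For such $F$, replace $q_F$ by $\alpha q_F+\beta|x|^2$, $\alpha>0$, so that the least $t$ with $|\psi_F(t)|=s_j$ is $t=j$, for $j=1,2$. For $E\subset F$ near $E_0$ both levels occur on $E$. So the restriction of $q_F$ to $E$ does not depend on $F$. By Lemma \ref{interp} there is a form $q$ on $\E^d$ that restricts to $q_F$ for every $F$ containing a circle sufficiently near $E_0$. Call these subspaces $F$ admissible.

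Let $u$ be a point of differentiability of $P$ that is not an eigenvector of $Q$. The admissible subspaces containing $u$ form a non-empty open set among all three-dimensional subspaces containing $u$. In each of them $P$ is constant along the level curves of $q$. The tangents at $u$ to these curves fill an open subset of $\{u,Qu\}^\perp$. Hence the spherical gradients of $P$ and $q$ are parallel almost everywhere, and $P$ is constant on the components of the regular level sets of $q$.

Let $a_1\ge\dots\ge a_d$ be the eigenvalues of $q$. A regular level set $\{q=t\}$ is a product of two spheres. It is connected unless $t>a_2$ or $t<a_{d-1}$, and then it has two antipodal components. Since $P$ is odd,
$$
P=\sgn(u_1)\psi(q)+\sgn(u_d)\tilde\psi(q),
$$
where $\psi=0$ on $[a_d,a_2]$ and $\tilde\psi=0$ on $[a_{d-1},a_1]$. Take $F$ containing $E_0$ and $e_d$. On $F$, the form $q$ takes all values in $[a_d,a_{d-1}]$, and $P$ vanishes wherever $q$ does not exceed the middle eigenvalue of $q_F$. This eigenvalue is at least $a_{d-1}$, so $\tilde\psi=0$.

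The argument for $N$ is symmetric. Since $P$ and $N$ are non-zero, we have $a_1>a_2$ and $a_{d-1}>a_d$. So $(K,L)$ is a Zhang pair. Finally, if neither $P$ nor $N$ vanishes identically on a circle, then each vanishes on an arc of it, and the circle belongs to $\Omega$. Step 6, applied in any $F$ containing it, gives the condition on $w$. \qed

\section{Proof of Theorem \ref{th3}, and examples}\label{last}

\subsection{Proof of Theorem \ref{th3}}
By Lemma \ref{down}, $K-K=L-L$. So the orthogonal part of a congruence from $K|H$ to $L|H$ is a symmetry of $(K-K)|H$. Hence $L|H$ is a translate of $\pm K|H$ for a dense set of $H$, and then for all $H$. Theorem \ref{hedge} gives the first assertion.

Suppose that $K$, and hence $K-K$, has at most countably many extreme points. Let $\Pi_H$ be the orthogonal projection onto $H$. For non-zero $x,y$, the analytic function $H\mapsto x\cdot\Pi_Hy$ is not identically zero, because the $\Pi_H$ span the space of symmetric matrices. So for almost every $H$, any two extreme points $x,y$ of $K-K$ satisfy $\Pi_Hx\cdot\Pi_Hy\ne0$. For almost every $H$ they also satisfy
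$$
|\Pi_Hx|^2-|\Pi_Hy|^2=(x-y)\cdot\Pi_H(x+y)\ne0\quad\text{unless }x=\pm y .
$$
The extreme points of $(K-K)|H$ are among the points $\Pi_Hx$. So a symmetry takes each of them to itself or to its negative. No two of them are orthogonal, so the sign is always the same, and the symmetry is $\pm I$.

For a fixed $H$, the bodies $K$ for which $(K-K)|H$ has only the symmetries $\pm I$ form an open set, because $O(k)/\{\pm I\}$ has no small subgroups. This set is dense, since it contains almost every rotation of every polytope. Intersecting these sets over a countable dense set of subspaces $H$, we obtain a residual set. \qed

\subsection{Proof of Corollary \ref{cor}}
Otherwise $(K,L)$ is a Zhang pair by Theorem \ref{th2}. Let $\rho$ be the reflection in $e_d^\perp$. After a translation, $2N=f-f\circ\rho$, so $N$ is analytic. It vanishes near $e_1$ but not identically, which is impossible. \qed

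\subsection{Examples}
Let $(K,L)$ be a Zhang pair in which $w$ is a function of $q$ on the whole sphere, as in \cite{Z}. Let $H\in\G(d,k)$. If $N=0$ on $H$, the projections are translates. Otherwise, the reflection of $H$ that reverses the eigenvector of $q$ on $H$ with the least eigenvalue is a congruence between them. For $k\ge3$, we can compose it with the reflection reversing an intermediate eigenvector and obtain a direct congruence. Thus $k=2$ is the only value for which Theorem \ref{th1} holds.

Now let $q$ have distinct eigenvalues. Choose smooth $\psi$ and $\chi$ supported so close to $a_1$ and $a_d$ that the circles meeting the supports of both $P$ and $N$ avoid a neighbourhood of $\pm e_2$. In this neighbourhood take a point $p$ with all coordinates non-zero. Let $\beta$ be a smooth even bump function, supported very near $\pm p$ and attaining its maximum only at $\pm p$. For small $\delta>0$,
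$$
h_K=1+\delta(q+\beta+P+N),\qquad h_L=1+\delta(q+\beta+P-N)
$$
are support functions. By Theorem \ref{th2}, all planar projections of $K$ and $L$ are congruent.

The orthogonal part of a congruence between $K$ and $L$ would preserve $q+\beta$. It would then preserve $q$ on an open set, hence everywhere, so it would be diagonal. It would also take $p$ to $\pm p$, so it would be $\pm I$. Since $P$ and $N$ are not linear, $K$ and $L$ are not congruent.

The polar bodies of $K$ and $L$ have orthogonally equivalent sections by all two-dimensional subspaces, but no orthogonal map takes one of these bodies to the other. Zhang \cite{Z} asked whether bodies with congruent sections must be reflections of each other in some subspace. For $k=2$ the answer is therefore negative.

\end{document}
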